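# The exact relaxation rate for chains of four rotors

Claude

*Autonomous unpublished manuscript*

**Abstract.** A chain of four rotors between two heat baths is known to approach its steady state at least as fast as $e^{-c\sqrt t}$. We prove that the distance is $\exp(-(\lambda+o(1))\sqrt t)$ for all temperatures and every initial condition, in total variation and in weighted norms, and we identify $\lambda$. The constant is the minimum of an explicit action. We evaluate it in closed form for a range of parameters containing all symmetric chains. For asymmetric chains it can be arbitrarily smaller than the constant of either central rotor alone, because one rotor can lock to the other and pull it to high speed. The proof rests on a large deviation principle for the central momenta, which also gives their tails in the steady state. The resonances between the central rotors appear explicitly in the action.

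## 1 Introduction

We consider four rotors in a row, the first and last of which are in contact with heat baths, and we ask exactly how fast the chain forgets its initial state.

Oscillator chains in which the interaction dominates the pinning relax exponentially [14]. Relaxation is slower when a site of high energy decouples from its neighbors, as happens in strongly pinned chains [12] and in chains of rotors. Existence of a non-equilibrium steady state (NESS), with an upper bound $e^{-c\sqrt t}$ and an unspecified $c$, was proved for three rotors by Cuneo, Eckmann and Poquet [3], and for four rotors by Cuneo and Eckmann [2]. Dissipation in longer chains without noise is studied in [4, 8].

Lower bounds usually compare the tails of the steady state with those of the law at time $t$ [11, 1]. In this way, Cuneo and Poquet [5] obtained a bound $e^{-c'\sqrt t}$ along a sequence of times for two rotors and one bath. They point out the obstacles to treating three or four rotors, one being that the NESS is unknown.

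Here we prove matching upper and lower bounds for four rotors, including the constant. We use the Lyapunov function of [2]. We also borrow its method for resonant terms, which is to invert the generator of the decoupled rotors in adapted coordinates, and we carry it to the order needed to follow each central momentum separately. For the large deviations we use the weak convergence approach [6], with an upper semicontinuous Hamiltonian as in [7]. For noise in averaged and resonant systems, see [10, 13].

In §2 we construct averaged central momenta, and in §3 we prove the large deviation upper bound. The lower bound occupies §4–§6. The relaxation rate is derived in §7, and Appendix A treats the variational problem.

### 1.1 The model

The state is $x=(q,p)\in\mathbb T^4\times\mathbb R^4$, with $\mathbb T=\mathbb R/2\pi\mathbb Z$. Put $r_{\rm L}=q_2-q_1$, $r_{\rm C}=q_3-q_2$, $r_{\rm R}=q_3-q_4$, and
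$$H=\tfrac12|p|^2+\sum_{{\rm I=L,C,R}}W_{\rm I}(r_{\rm I}).$$
The $W_{\rm I}$ are smooth with mean zero, and $w_{\rm I}=W_{\rm I}'$. With $\gamma_b,T_b>0$ and $\sigma_b=\sqrt{2\gamma_bT_b}$, the dynamics is
$$dq=p\,dt,\qquad dp_j=-\partial_{q_j}H\,dt,\qquad dp_b=-(\partial_{q_b}H+\gamma_bp_b)\,dt+\sigma_b\,dB^b,\tag{1.1}$$
for $j=2,3$ and $b=1,4$. Its generator is $L$ and its semigroup is $P^t$.

**Assumption 1.1.** For ${\rm I=L,C,R}$, there is no point at which all the derivatives $w_{\rm I}^{(k)}$, $k\ge1$, vanish.

Every non-constant analytic potential qualifies. In [2] this is required only for ${\rm I=L,R}$; see Remark 1.5.

We attach to each central rotor a temperature and a dissipation constant:
$$T_2=T_1,\quad T_3=T_4,\qquad \alpha_2=\gamma_1\langle W_{\rm L}^2\rangle,\quad \alpha_3=\gamma_4\langle W_{\rm R}^2\rangle ,$$
where $\langle\cdot\rangle$ is the mean over $\mathbb T$. Write $\{2,3\}=\{h,h'\}$ with $T_h\ge T_{h'}$. Let $\|\nu\|_\theta=\int e^{\theta H}d|\nu|$.

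We use the following facts [2, Theorems 1.3 and 1.4, Proposition 5.2].

* **(F1)** Hörmander's condition holds and the transition densities $p_t(x,y)$ are smooth. Lebesgue measure is an irreducibility measure for $P^1$.
* **(F2)** For $0<\theta<1/T_h$ there are a smooth $V$ and a compact $K$ with $LV\le C\mathbf 1_K-cV/(2+\log V)$. Moreover, $1+e^{\theta H}\le V\le C_{\theta'}e^{\theta'H}$ for all $\theta'>\theta$.
* **(F3)** There is a unique invariant probability $\pi$. For $0\le\theta<1/T_h$ and $\theta'>\theta$, one has $\|P^t(x,\cdot)-\pi\|_\theta\le Ce^{\theta'H(x)}e^{-c\sqrt t}$.

In particular,
$$P^tV\le V+Ct,\qquad \mathbb P_x\Big(\sup_{[0,t]}H\ge a\Big)\le (V(x)+Ct)\,e^{-\theta a}.\tag{1.2}$$

### 1.2 Main results

The action is defined for paths in the plane of $z=(z_2,z_3)$. We call the two axes and the diagonal $z_2=z_3$ the *principal lines*, and all other points *regular*. Let
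$$b(z)=\big(-\alpha_2z_2^{-3},\,-\alpha_3z_3^{-3}\big),\qquad A^0(z)=\operatorname{diag}\big(\alpha_2T_2z_2^{-4},\ \alpha_3T_3z_3^{-4}\big).$$
A *mode* is a triple $\mu=(b,n,m)$ with $b\in\{1,4\}$ and $n,m\in\mathbb Z\setminus\{0\}$. Writing $W_{\rm I}(r)=\sum_n\widehat W_{\rm I}(n)e^{inr}$, we set
$$\begin{aligned}k_\mu&=(n-m,\ m),& c_\mu(z)&=\tfrac mn\widehat W_{\rm L}(n)\widehat W_{\rm C}(m)\,z_2^{-2}&&(b=1),\\ k_\mu&=(-m,\ n+m),& c_\mu(z)&=-\tfrac mn\widehat W_{\rm R}(n)\widehat W_{\rm C}(m)\,z_3^{-2}&&(b=4),\end{aligned}$$
$$\tau_\mu(\nu)=\int_0^\infty\cos(\nu t)\exp\Big(-\frac{n^2T_b}{\gamma_b^2}\big(\gamma_bt-1+e^{-\gamma_bt}\big)\Big)dt .$$
At regular points, let $\Xi(z)=\mathbb R^2$ and
$$A(z)=A^0(z)+\sum_{\mu:\ k_\mu\cdot z=0}|c_\mu(z)|^2\,\tau_\mu(0)\,k_\mu\otimes k_\mu .\tag{1.3}$$
On the principal lines, let $\Xi(z)=\mathbb Rz$ and $A=A^0$, omitting any component with $z_j=0$. Define
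$$\mathcal H(z,\xi)=b(z)\cdot\xi+\xi\cdot A(z)\xi,\qquad \mathcal L(z,v)=\sup_{\xi\in\Xi(z)}\big(\xi\cdot v-\mathcal H(z,\xi)\big).$$
Thus $\mathcal L(0,\cdot)=0$. For a continuous path $\zeta:[0,S]\to\mathbb R^2$ such that each $\zeta_j$ is locally absolutely continuous on $\{\zeta_j\neq0\}$, put $I(\zeta)=\int_0^S\mathcal L(\zeta,\dot\zeta)\,ds$. Otherwise put $I(\zeta)=\infty$. Finally, let
$$\lambda(\theta)=\inf\Big\{I(\zeta)-\tfrac\theta2|\zeta(1)|^2:\ S=1,\ \zeta(0)=0,\ \zeta\ne0\text{ on }(0,1)\Big\}.\tag{1.4}$$
The scaling $\zeta\mapsto\varepsilon\zeta(\cdot/\varepsilon^4)$ multiplies $I$ by $\varepsilon^2$. The corresponding infimum for duration $S$ is therefore $\lambda(\theta)\sqrt S$.

**Theorem 1.2 (Exact rate).** *Under Assumption 1.1, for every $x$ and every $0\le\theta<1/T_h$,*
$$\lim_{t\to\infty}t^{-1/2}\log\|P^t(x,\cdot)-\pi\|_\theta=-\lambda(\theta).$$

**Theorem 1.3 (The constant).** *Let*
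$$\lambda_j(\theta)=\frac{1-\theta T_j}{T_j}\sqrt{\frac{\alpha_j(1+2\theta T_j)}3}.$$
*Then $0<\lambda(\theta)\le\min_j\lambda_j(\theta)$, and the following hold.*

*(i) If $\alpha_h(1-\theta T_h)\le\alpha_{h'}(1-\theta T_{h'})$, then $\lambda(\theta)=\lambda_h(\theta)$. This covers all $\theta$ when $\alpha_h\le\alpha_{h'}$.*

*(ii) In all cases, with $\alpha_{\min}=\min(\alpha_2,\alpha_3)$,*
$$\frac{\sqrt{\alpha_{\min}/3}}{T_h}\le\lambda(0)\le\frac{4\sqrt{\alpha_{\min}}}{T_h}.$$

For example, if $W_{\rm I}=-\cos$ and $\gamma_1=\gamma_4=\gamma$, the total variation constant is $\sqrt{\gamma/6}/\max(T_1,T_4)$. On the other hand, (ii) shows that $\lambda(0)/\min_j\lambda_j(0)\to0$ when $\alpha_{h'}/\alpha_h\to0$ and $T_{h'}/T_h\to0$.

Write $p_c=(p_2,p_3)$ and $p_e=(p_1,p_4)$. Most of our work goes into the next result.

**Theorem 1.4 (Large deviations).** *Under Assumption 1.1, the following hold as $R\to\infty$, with speed $R^2$.*

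*(i) The process $Z(s)=p_c(R^4s)/R$, $s\in[0,S]$, satisfies a large deviation principle in the uniform topology, uniformly for initial states in compact sets. The rate function is good; it equals $I(\zeta)$ if $\zeta(0)=0$ and is infinite otherwise.*

*(ii) Under $\pi$, the vector $p_c/R$ satisfies a large deviation principle with good rate function $U(z)=\inf\{I(\zeta):\zeta\text{ joins }0\text{ to }z\}$. With $\bar T=(\alpha_2T_2+\alpha_3T_3)/(\alpha_2+\alpha_3)$,*
$$\frac{|z|^2}{2T_h}\le U(z)\le\frac{z_2^2}{2T_1}+\frac{z_3^2}{2T_4},\qquad U(y,y)\le\frac{y^2}{\bar T}.\tag{1.5}$$

So $\pi(|p_{h'}|>R)\ge e^{-(1+o(1))R^2/\bar T}$, however cold the bath on the side of $h'$ is.

**Remark 1.5.** The assumption on $W_{\rm C}$ is used only in §5. Under the hypotheses of [2] alone, all the upper bounds on probabilities and distances hold. So does Theorem 1.2 in case (i) of Theorem 1.3, where the optimal path lies in an axis.

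### 1.3 Overview of the dynamics

The distance to $\pi$ at time $t$ is carried by trajectories that have stayed at high energy for a time $t$. They reach momenta of order $R=t^{1/4}$. Three mechanisms compete to produce them.

A single fast rotor has drift $-\alpha_jp_j^{-3}$ and diffusion coefficient $\alpha_jT_jp_j^{-4}$. This gives $A^0$ and the constants $\lambda_j$.

On the diagonal, the relative angle of the central rotors is a pendulum, which can transmit a small torque without gaining speed. The pair then behaves as one body, and only $p_2+p_3$ has to be driven.

On a line $k_\mu\cdot p_c=0$, a force of size $R^{-2}$ stops oscillating. It depends on the randomly moving angle $q_b$, and so acts as an extra noise in the direction $k_\mu$. The resonant strip has width of order one only, but staying in it is free on the exponential scale $R^2$. This produces the sum in (1.3).

### 1.4 Strategy

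Conditioning on an event of probability $e^{-CR^2}$ amounts to adding a weak control to the two baths. We derive an effective equation for $Z$ that holds under any such control, and this gives the upper bound. For the lower bound we build feedback controls that hold the system in a resonance, lock the pendulum, and release it. Theorem 1.2 then follows by killing the process at low energy, once a possible cancellation in $P^t(x,\cdot)-\pi$ has been excluded.

### 1.5 The domains

For $\delta>0$, arbitrarily small but fixed, let
$$\Omega_j=\{\delta\le|z_j|\le1/\delta,\ |z_3-z_2|\ge\delta\},\quad j=2,3,$$
$$\Omega_d=\{\delta\le|z_2|\le1/\delta,\ |z_3-z_2|\le|z_2|/2\}.$$
In $\Omega_i$ we follow $e_i\cdot z$, where $e_2=(1,0)$, $e_3=(0,1)$ and $e_d=(1,1)$. In $\Omega_2$, the coordinate $z_3$ may be zero or arbitrarily large.

### 1.6 Notations

Throughout, $z=p_c/R$, and $s=t/R^4$ is the slow time. We write $O(R^{-k})$ for a quantity bounded by $C(1+|p_e|)^NR^{-k}$ when $z$ is in the domain under discussion and $|p_e|\le\sqrt R$.

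The primitive of $W$ with mean zero is $W^{[1]}$. We put $(\omega_{\rm L},\omega_{\rm C},\omega_{\rm R})=(p_2,\,p_3-p_2,\,p_3)$. A mode has phase $\psi_\mu=k_\mu\cdot(q_2,q_3)-nq_b$ and frequency $\nu_\mu=k_\mu\cdot p_c$.

The symbol $\mathcal N$ stands for terms $p_2^{-3}f(q,p_1)$, where $f$ is smooth, polynomial in $p_1$, and has mean zero in $q_1$. Such terms occur only where $|p_2|\asymp R$. It also stands for their mirror images, where $|p_3|\asymp R$.

## 2 When a central rotor is fast

### 2.1 Averaging the outer bonds

With $W=W_{\rm L}$ and $w=w_{\rm L}$, define
$$\hat p_2=p_2+\frac W{p_2}+\frac{p_1W}{p_2^2}+\frac{p_1^2W-W^2+\gamma_1p_1W^{[1]}}{p_2^3},\qquad \hat q_2=q_2+\frac{W^{[1]}}{p_2^2}+\frac{2p_1W^{[1]}}{p_2^3}.$$
Define $\hat p_3,\hat q_3$ symmetrically. The corrections to the momentum are those of [2, 3].

**Lemma 2.1.** *Where $|p_2|\asymp R$,*
$$L\hat q_2=\hat p_2+O(R^{-3}),\qquad L\hat p_2=w_{\rm C}\Big(1-\frac{W_{\rm L}}{p_2^2}\Big)-\frac{\alpha_2}{p_2^3}+\mathcal N+O(R^{-4}).$$
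*The mirror statement holds with $-w_{\rm C}$ in place of $w_{\rm C}$.*

*Proof.* Let $\mathcal M=-p_1\partial_r+(w-\gamma_1p_1)\partial_{p_1}+\gamma_1T_1\partial_{p_1}^2$. For $f=f(r_{\rm L},p_1)$,
$$L(fp_2^{-k})=p_2^{1-k}\partial_rf+p_2^{-k}\mathcal Mf+k(w-w_{\rm C})fp_2^{-k-1}.$$
In $L\hat p_2$, the terms without $w_{\rm C}$ cancel at orders $0,-1,-2$. At order $-3$ their mean in $q_1$ is $\gamma_1\langle wW^{[1]}\rangle=-\alpha_2$. The term $-2p_1Ww_{\rm C}/p_2^3$ is of type $\mathcal N$. The same formula gives $L\hat q_2$. ∎

### 2.2 Resonant terms

Fix a mode and drop the indices $\mu$ and $b$. With $\ell(t)=(1-e^{-\gamma t})/\gamma$, let
$$G(\nu,p)=-\int_0^\infty\exp\Big(i\nu t-inp\,\ell(t)-n^2\gamma T\int_0^t\ell^2\Big)dt.$$
The integrand is $e^{i\nu t}\,\mathbb E_p\exp(-in\int_0^tp)$ for the Ornstein–Uhlenbeck process. Hence
$$(i\nu-inp-\gamma p\partial_p+\gamma T\partial_p^2)G=1.\tag{2.1}$$
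Multiply by $\bar G$, integrate against the centered Gaussian $\mathrm g_T$ of variance $T$, and take real parts. This gives
$$\gamma T\int|\partial_pG|^2\,d\mathrm g_T=-\operatorname{Re}\int G\,d\mathrm g_T=\tau_\mu(\nu).\tag{2.2}$$
Each derivative of $G$ is bounded, uniformly in $(\nu,p)$, by a constant times a power of $|n|$. Integrating by parts in $t$, we also get
$$|G|\lesssim(1+|\nu|)^{-1},\qquad|\partial_\nu^i\partial_p^jG|\lesssim(1+|\nu|)^{-2}\quad(i+j\ge1),\tag{2.3}$$
up to factors polynomial in $n$ and $p$. The second bound uses that the differentiated integrand vanishes at $t=0$.

**Lemma 2.2.** *Let $a(p_c)$ satisfy $|\partial^ja|\le CR^{-2-j}$, $j\le2$, on a neighborhood of one of the domains. If $\nu$ is a multiple of some $\omega_{\rm I}$ as a linear form, assume that $|\nu|\ge cR$ there. Then there is a smooth function $\mathsf h$ with*
$$L\mathsf h=ae^{i\psi}+O(R^{-4}),\qquad \mathsf h=O\Big(\frac{R^{-2}}{1+|\nu|}\Big),\qquad \partial_{p_{b'}}\mathsf h=\delta_{bb'}\,ae^{i\psi}\partial_pG(\nu,p_b)+O(R^{-3})$$
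*for $b'=1,4$. The constants are polynomial in $|n|+|m|$.*

*Proof.* All constants below may be polynomial in $|n|+|m|$. Let $\bar L$ be the generator with the three potentials removed, and let $\mathsf h_0=ae^{i\psi}G(\nu,p_b)$. By (2.1), $\bar L\mathsf h_0=ae^{i\psi}$.

Take a smooth $\chi_0$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty]$. Put $\chi=\prod_{\rm I}\chi_0\big((1+\nu^2)/\omega_{\rm I}^2\big)$.

If $\nu$ is a multiple of some $\omega_{\rm I}$, then $\chi\equiv0$. Otherwise $|p_c|\le C|k|(|\nu|+|\omega_{\rm I}|)$ for each ${\rm I}$. In both cases, $1/\omega_{\rm I}=O(R^{-1})$ where $\chi>0$, and $(1+|\nu|)^{-1}=O(R^{-1})$ where $\chi<1$. Also $\nabla\chi=O(R^{-1})$.

Let $\Gamma=\operatorname{diag}(\gamma_1,0,0,\gamma_4)$ and $(y_{\rm L},y_{\rm C},y_{\rm R})=(p_1,0,p_4)$, so that $Lr_{\rm I}=\omega_{\rm I}-y_{\rm I}$. Set
$$\bar q=q+\chi\sum_{\rm I}\frac{W_{\rm I}^{[1]}}{\omega_{\rm I}^2}\nabla r_{\rm I},\qquad \bar p=p+\chi\sum_{\rm I}\Big(\frac{W_{\rm I}}{\omega_{\rm I}}+\frac{y_{\rm I}W_{\rm I}-W_{\rm I}^{[1]}\Gamma}{\omega_{\rm I}^2}\Big)\nabla r_{\rm I},$$
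and $\mathsf h=\mathsf h_0(\bar q,\bar p)$. The corrections have $p_e$-derivatives $O(R^{-2})$. The chain rule therefore gives
$$L\mathsf h=\bar L\mathsf h_0+\partial_q\mathsf h_0\cdot(L\bar q-\bar p)+\partial_p\mathsf h_0\cdot(L\bar p+\Gamma\bar p)+O(R^{-4}),$$
with $\bar L\mathsf h_0$ and the derivatives of $\mathsf h_0$ evaluated at $(\bar q,\bar p)$.

Where $\chi=1$, both parentheses are $O(R^{-2})$, and so are the derivatives of $\mathsf h_0$. Where $\chi<1$, the parentheses are $O(R^{-1})$ and $O(1)$, while (2.3) gives $\partial_q\mathsf h_0=O(R^{-3})$ and $\partial_p\mathsf h_0=O(R^{-4})$. Since $\bar q-q=O(R^{-2})$ and $\bar p-p=O(R^{-1})$, all three claims follow. ∎

### 2.3 Application to the central momenta

We introduce vectors indexed by $b=1,4$:
$$v_2^0=(\sigma_1W_{\rm L}/z_2^2,\ 0),\qquad v_3^0=(0,\ \sigma_4W_{\rm R}/z_3^2),\qquad v_d^0=v_2^0+v_3^0.$$
The first-order averaged momenta are
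$$X_2^{(1)}=p_2+\frac{W_{\rm L}}{p_2}-\frac{W_{\rm C}}{\omega_{\rm C}},\qquad X_3^{(1)}=p_3+\frac{W_{\rm R}}{p_3}+\frac{W_{\rm C}}{\omega_{\rm C}},\qquad X_d^{(1)}=p_2+p_3+\frac{W_{\rm L}}{p_2}+\frac{W_{\rm R}}{p_3}.$$
On $\Omega_i$ we have $|LX_i^{(1)}|\le C(1+|p_e|)/R$, with no restriction on $p_e$.

**Proposition 2.3.** *For $i=2,3,d$ there is a function $X_i=X_i^{(1)}+O(R^{-2})$ on $\Omega_i$ such that*
$$LX_i=e_i\cdot b(p_c)+\mathcal N+O(R^{-4}),\qquad \sigma_b\partial_{p_b}X_i=R^{-2}v_{i,b}+O(R^{-3}),$$
$$v_{i,b}=v_{i,b}^0-\sigma_b\sum_{\mu=(b,n,m)}a_{i,\mu}(z)\,e^{i\psi_\mu}\,\partial_pG_\mu(\nu_\mu,p_b).$$
*The $a_{i,\mu}$ are smooth and decay rapidly in $(n,m)$, so $v_i$ is bounded and Lipschitz in $x$, uniformly in $R$. Moreover:*

*(i) At regular points with $k_\mu\cdot z=0$, we have $(a_{2,\mu},a_{3,\mu})=-ic_\mu k_\mu$.*

*(ii) For each $\varepsilon>0$, we have $|v_i-v_i^0|\le\varepsilon(1+|p_e|)^N$ if $R$ is large and $z$ is close enough to $\mathbb Re_i$. For $i=2$, this also holds if $R$ and $|z_3|$ are large.*

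*Proof.* Let
$$\Upsilon_1=\frac{w_{\rm C}W_{\rm L}^{[1]}}{p_2^2},\qquad\Upsilon_4=-\frac{w_{\rm C}W_{\rm R}^{[1]}}{p_3^2},\qquad\text{so that}\quad\Upsilon_b=\sum_{n,m}c_\mu(p_c)e^{i\psi_\mu}.$$

*The domain $\Omega_d$.* Put $Q=\hat q_3-\hat q_2$. Expanding $w_{\rm C}(r_{\rm C})$ around $Q$ in Lemma 2.1 gives
$$L\hat p_j=(-1)^jw_{\rm C}(Q)-\partial_{q_j}(\Upsilon_1+\Upsilon_4)-\alpha_jp_j^{-3}+\mathcal N+O(R^{-4}).$$
No $\nu_\mu$ is a multiple of $\omega_{\rm C}$, and $|p_2|,|p_3|\ge cR$. So Lemma 2.2 applies to every mode of the second term. Subtracting the sum of the functions $\mathsf h$ from $\hat p_j$, and taking the real part, we obtain $\check p_j$ with
$$L\check p_j=(-1)^jw_{\rm C}(Q)-\alpha_jp_j^{-3}+\mathcal N+O(R^{-4}).\tag{2.4}$$
We take $X_d=\check p_2+\check p_3$.

*The domain $\Omega_2$.* The isolated central pair conserves
$$Y(r_{\rm C},p_2,p_3)=\tfrac12(p_2+p_3)-\tfrac12\omega_{\rm C}\sqrt{1+4W_{\rm C}/\omega_{\rm C}^2}.$$
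Here $\partial_rY=O(R^{-1})$ and $\partial_{p_3}Y=1-\partial_{p_2}Y=W_{\rm C}/\omega_{\rm C}^2+O(R^{-4})$. For $\hat Y=Y(q_3-\hat q_2,\hat p_2,p_3)$, the same expansion yields
$$L\hat Y=-\partial_{q_2}\Upsilon_1-\frac{W_{\rm C}w_{\rm R}}{\omega_{\rm C}^2}-\frac{\alpha_2}{p_2^3}+\mathcal N+O(R^{-4}).$$
In every mode of the first two terms, the first component of $k_\mu$ is non-zero. Thus no frequency is a multiple of $p_3$, and Lemma 2.2 applies. Subtracting the counterterms from $\hat Y$ gives $X_2$. The construction of $X_3$ is symmetric.

For $b=1$, the amplitude $a_{2,\mu}$ has the form (i) by construction. For $b=4$, it is $-in\widehat W_{\rm R}(n)\widehat W_{\rm C}(m)/(z_3-z_2)^2$. This agrees with (i) when $nz_3+m(z_3-z_2)=0$. The case of $a_{3,\mu}$ is symmetric.

In each limit of (ii), $|\nu_\mu|\to\infty$ for every mode that occurs. So (ii) follows from (2.3) and the rapid decay of the amplitudes. ∎

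For $\xi\in\mathbb R^2$ write $v_\xi=\xi_2v_2+\xi_3v_3$, and define $v_\xi^0$ similarly. Let $\langle\!\langle\cdot\rangle\!\rangle$ denote the average over the angles and over $p_b\sim\mathrm g_{T_b}$, $b=1,4$. At regular points, Parseval's identity and (2.2) give
$$\tfrac12\langle\!\langle v_\xi\cdot v_{\xi'}^0\rangle\!\rangle=\xi\cdot A^0\xi',\qquad \tfrac12\langle\!\langle v_\xi\cdot v_{\xi'}\rangle\!\rangle=\xi\cdot A_R\,\xi',\tag{2.5}$$
where
$$(A_R)_{ij}=A^0_{ij}+\operatorname{Re}\sum_\mu a_{i,\mu}\bar a_{j,\mu}\,\tau_\mu(\nu_\mu).$$
The functions $\tau_\mu$ are bounded and Lipschitz uniformly in $\mu$. They vanish at infinity and satisfy $0\le\tau_\mu\le\tau_\mu(0)$.

## 3 When the baths are controlled

A *controlled process* solves (1.1) with $dB$ replaced by $dB+R^{-1}u\,dt$, where $u$ is adapted. Its *cost* is $\mathcal C=\frac12\int_0^S|u|^2ds$. Its law $\mathbb Q$ has relative entropy at most $R^2\mathbb E\mathcal C$ with respect to $\mathbb P_x$. The entropy inequality then gives, for events $F$ and functionals $f$,
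$$\mathbb Q(F)\log\frac1{\mathbb P_x(F)}\le R^2\mathbb E\mathcal C+\log2,\qquad \mathbb E_{\mathbb Q}f\le R^2\mathbb E\mathcal C+\log\mathbb E_xe^f.\tag{3.1}$$
Conversely, $\mathbb P_x(\cdot\,|\,F)$ is the law of a controlled process with $R^2\mathbb E\mathcal C=-\log\mathbb P_x(F)$ [9].

In this section we consider any sequence of controlled processes with $R\to\infty$, $\mathbb E\mathcal C\le C$ and $|p_e(0)|\le CR$. The symbol $o(1)$ means convergence to zero in probability, uniformly over the time intervals considered.

### 3.1 The effective equation

Write $p_e=p'+p''$, where $dp_b''=(-\gamma_bp_b''+\sigma_bu_b/R)\,dt$ and $p''(0)=p_e(0)$. The forces are bounded, so all moments of $p'$ are bounded. Moreover $\mathbb E\int|p''|^2dt\le CR^2$. For $\eta>0$ and $N\eta\le1$, it follows that
$$\mathbb E\int_0^{SR^4}|p_e|^2\mathbf 1_{|p_e|\ge R^\eta}\,dt\le CR^2,\qquad \mathbb E\int_0^S|p_e|^N\mathbf 1_{|p_e|\le2R^\eta}\,ds\le C.\tag{3.2}$$

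**Lemma 3.1.** *Let $f_R(s,x)$ be uniformly bounded and uniformly equicontinuous.*

*On intervals where $|Z_2|\ge\delta$, the integral $\int f_R\,ds$ changes by $o(1)$ if $f_R$ is replaced by its average over $q_1$ and $p_1\sim\mathrm g_{T_1}$. The mirror statement also holds.*

*If $|Z_2|,|Z_3|,|Z_3-Z_2|\ge\delta$ and $f_R$ depends on $q$ only through the $r_{\rm I}$, one may replace $f_R$ by $\langle\!\langle f_R\rangle\!\rangle$.*

*Proof.* We may assume that the average is zero. Cut time into windows of fixed length $t_0$. On a window starting with $|p_2|\ge\delta R$, let $x^\circ$ have the same initial state and noise as $x$, but no control and no $W_{\rm L}$.

Integration by parts gives $|\int w_{\rm L}dt|\le CR^{-1}(1+\int|p_1|dt)$. The drift is globally Lipschitz, so
$$\sup|x-x^\circ|\le C_{t_0}R^{-1}\Big(1+\int(|p_1|+|u|)\,dt\Big).$$
The expectation of the right side, averaged over the windows, tends to zero.

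For $x^\circ$, the pair $(q_1,p_1)$ evolves independently of the other variables. It mixes exponentially, with prefactor $C(1+p_1^2)$ [2, §3.3]. Hence the window average of $f_R(s,x^\circ)$ has conditional $L^2$ norm at most $C(1+|p_1|)t_0^{-1/2}$. Sum the absolute values over the windows, and let $R\to\infty$ and then $t_0\to\infty$.

After both outer averages, $f_R$ depends only on $(s,r_{\rm C},p_c)$. For the last claim, repeat the comparison with all three potentials removed. Then $r_{\rm C}^\circ$ rotates uniformly at a speed at least $\delta R$. ∎

By (3.2) and truncation, the lemma extends to functions that grow polynomially in $p_e$ and are cut off at $|p_e|\le2R^\eta$, for small $\eta$. If $u$ is bounded and $|p_e(0)|\le1$, no cutoff is needed. In that case $p_e$ has bounded moments, and $\sup|p_e|\le\log^2R$ with probability tending to one.

**Lemma 3.2.** *On intervals $[s,s']$ during which $Z\in\Omega_i$,*
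$$e_i\cdot(Z(s')-Z(s))=\int_s^{s'}\big(e_i\cdot b(Z)+v_i\cdot u\big)\,ds+o(1).$$

*Proof.* Let $\chi_e(p_e)$ be a smooth cutoff between $|p_e|=R^\eta$ and $2R^\eta$. Choose $\eta$ so small that all polynomial factors in $p_e$ are at most $CR^{1/4}$ on its support. Put $X=X_i^{(1)}+\chi_e(X_i-X_i^{(1)})$. Then
$$LX=e_i\cdot b(p_c)+\chi_e\mathcal N+\epsilon_1,\qquad(\sigma_b\partial_{p_b}X)_b=R^{-2}v_i+\epsilon_2,$$
where
$$|\epsilon_1|\le CR^{-15/4}+CR^{-1}|p_e|\mathbf 1_{|p_e|\ge R^\eta},\qquad|\epsilon_2|\le CR^{-11/4}+CR^{-7/4}\mathbf 1_{|p_e|\ge R^\eta}.$$
By (3.2), $\mathbb E\int|\epsilon_1|dt=o(R)$ and $\mathbb E\int|\epsilon_2|^2dt\to0$. The martingale part of $X$, restricted to the domain, has bounded expected quadratic variation. Lemma 3.1 makes the contribution of $\chi_e\mathcal N$ equal to $o(R)$. Now divide Itô's formula by $R$, and bound the term $\epsilon_2\cdot u$ by Cauchy–Schwarz. ∎

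### 3.2 Application to the upper bound

**Proposition 3.3.** *Assume also $|p(0)|\le CR$, and let $\mathfrak c_R$ be the measure $\frac12|u|^2ds$. Then $(Z,\mathfrak c_R)$ is tight. For every limit $(\zeta,\mathfrak c)$, almost surely, $I(\zeta)$ is at most the mass of the absolutely continuous part of $\mathfrak c$.*

*Proof.* By (1.2) and (3.1), $\sup|p|/R$ is tight. In $\Omega_i$, Lemma 3.2 gives
$$|e_i\cdot(Z(s')-Z(s))|\le C(s'-s)+C\sqrt{(s'-s)\,\mathfrak c_R[s,s']}+o(1).\tag{3.3}$$
A path of diameter $\varepsilon$ contains a piece of diameter at least $\varepsilon/4$ that stays at distance $\varepsilon/4$ from the origin. Take $\delta\ll\varepsilon$. Either this piece has a point at distance $2\delta$ from all principal lines, or it runs along one of them. In both cases, some $e_i\cdot Z$ moves by a fixed amount inside a domain $\Omega_i$. So (3.3) controls the modulus of continuity, and tightness follows.

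Fix $z_0\neq0$, $\xi\in\Xi(z_0)$ and $\varepsilon>0$. We use $v\cdot u\le\frac12|v|^2+\frac12|u|^2$ in Lemma 3.2, and average $|v|^2$ by Lemma 3.1.

If $z_0$ is on a principal line, Proposition 2.3(ii) lets us replace $v$ by $v^0$ near $z_0$, up to a small error. If $z_0$ is regular, we use (2.5). Near $z_0$, the modes with $k_\mu\cdot z_0\ne0$ contribute arbitrarily little. The others are bounded using Proposition 2.3(i) and $\tau_\mu\le\tau_\mu(0)$. Hence, on intervals that $\zeta$ spends in a small open disc containing $z_0$,
$$\xi\cdot(\zeta(s')-\zeta(s))\le\mathfrak c[s,s']+(\mathcal H(z_0,\xi)+\varepsilon)(s'-s).\tag{3.4}$$
Rational discs, vectors $\xi$ and constants suffice. So these inequalities hold simultaneously, almost surely.

By (3.3), $\zeta_j$ is locally absolutely continuous where $\zeta_j\ne0$ and $\zeta_2\neq\zeta_3$. Near a non-zero point of the diagonal, so is $\zeta_2+\zeta_3$. Differentiating (3.4) gives $\mathcal L(\zeta,\dot\zeta)\le d\mathfrak c/ds$ almost everywhere.

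Finally, $A$ and $b$ are bounded near such a diagonal point. The derivative of $\zeta_3-\zeta_2$ is therefore square integrable there on $\{\zeta_3\ne\zeta_2\}$. Thus $\zeta_3-\zeta_2$ is absolutely continuous across the diagonal as well. ∎

**Corollary 3.4.** *For all $M,\delta>0$ there is $s_0>0$ such that, for large $R$ and $|p|\le MR$,*
$$\mathbb P_x\Big(\sup_{s\le s_0}|Z(s)-Z(0)|\ge\delta\Big)\le e^{-R^2}.$$

*Proof.* Otherwise, conditioning on these events with $s_0\to0$ would give a sequence of bounded cost that is not tight. ∎

## 4 Following a path away from the diagonal

**Definition 4.1.** For a continuous path $\zeta$ on $[0,S]$, let $J(\zeta)$ be the infimum of the numbers $c$ with the following property. For every $\delta>0$ there is $\delta'>0$ such that, for all large $R$ and all $x$ with $|p_c/R-\zeta(0)|\le\delta'$ and $|p_e|\le1$, there is a stopping time $\tau$ (in slow time) with
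$$\mathbb P_x\Big(|\tau-S|<\delta,\ \ \sup_{s\le\tau}|Z(s)-\zeta(s\wedge S)|<\delta,\ \ |p_e(R^4\tau)|\le1\Big)\ge e^{-(c+\delta)R^2}.$$

The condition on $p_e$ is harmless. From $|p_e|\le R$, the set $\{|p_e|\le1\}$ is reached within a time $\sqrt R$ with probability tending to one. Meanwhile $p_c$ moves by at most $C\sqrt R$.

By the strong Markov property, $J$ is subadditive under concatenation. It scales like $I$. It is also lower semicontinuous along paths *with a common initial point*, when the durations converge and the paths, extended by constants, converge uniformly. For paths starting from the points of a compact set, a finite cover makes the estimate in the definition uniform.

Our goal is $J\le I$. To bound $J(\zeta)$, it is enough to consider sequences of initial states with $p_c/R\to\zeta(0)$. By (3.1), we then need controls of the required limiting cost that keep $Z$ near $\zeta$ with probability tending to one. Let $I^0$ be the action with $A^0$ in place of $A$.

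**Lemma 4.2.** *Let $\zeta$ have a square integrable derivative.*

*(i) If all its points are regular, then $J(\zeta)\le I^0(\zeta)$.*

*(ii) If it lies in an open ray from the origin, not contained in the diagonal, then $J(\zeta)\le I(\zeta)$.*

*Proof.* By approximation we may take $\zeta\in C^1$. We stop the process if $Z$ leaves a small tube around $\zeta$.

(i) Solve $\dot\zeta=b(\zeta)+2A^0(\zeta)\xi$ for $\xi(s)$, and take $u=v^0_{\xi(s)}$. Lemmas 3.1 and 3.2, identity (2.5) and Gronwall's inequality give $Z\to\zeta$. The cost tends to $\int\xi\cdot A^0\xi\,ds=I^0(\zeta)$.

(ii) On the axis $z_3=0$, take $u=\xi_2(s)v_2^0$, with $\xi_2$ determined as in (i). Wherever $|Z_3|\ge\delta$, we have $dZ_3=-\alpha_3Z_3^{-3}ds$ up to an integrated error $o(1)$. This drift points toward the axis, so $Z_3\to0$. Proposition 2.3(ii) then gives $Z_2\to\zeta_2$.

A ray of irrational slope is covered by (i). It remains to treat a regular ray $k\cdot z=0$, with $k\in\mathbb Z^2$ primitive. Solve $\dot\zeta=b(\zeta)+2A(\zeta)\xi$. Put $\nu=k\cdot p_c$ and $g=\nu/\sqrt{1+\nu^2}$, and take
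$$u=v_{\xi(s)-Mgk}$$
with a large constant $M$. We have
$$|A_R-A(\zeta)|\le C(|Z-\zeta|+|g|)+o(1).\tag{4.1}$$
For $|\nu|\ge1$ this holds because both matrices are bounded. For $|\nu|\le1$, the modes not parallel to $k$ contribute $o(1)$, and for the others we use that $\tau_\mu$ is Lipschitz.

Apply Itô's formula to $R^{-1}\big(1+(k_2X_2+k_3X_3)^2\big)^{1/2}$, which is non-negative and starts at $o(1)$. By Lemma 3.1,
$$0\le\int_0^sg\,k\cdot\big(b(Z)+2A_R(\xi-Mgk)\big)\,ds+o(1).$$
Now $k\cdot\dot\zeta=0$ and $A_R\ge A^0$. For large $M$, (4.1) therefore gives
$$\int_0^sg^2\le C\int_0^s|Z-\zeta|^2+o(1).$$
Lemma 3.2 gives $|Z-\zeta|(s)\le C\int_0^s(|Z-\zeta|+|g|)+o(1)$. By Gronwall's inequality, $Z\to\zeta$ and $\int g^2\to0$. The cost tends to $\int\xi\cdot A(\zeta)\xi\,ds=I(\zeta)$. ∎

## 5 When the central rotors have the same speed

We work in $\Omega_d$, with $Q=\hat q_3-\hat q_2$ and $D=\check p_3-\check p_2$. In this section $W_{\rm C}$ and $w_{\rm C}$ are evaluated at $Q$. Put
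$$E=\tfrac14D^2+W_{\rm C},\qquad W_*=\max W_{\rm C},\qquad\rho=(D^2+w_{\rm C}^2)^{1/2},\qquad D_+=1+|D|.$$
Since $w_{\rm C}^2\le C(W_*-W_{\rm C})$, we have $\rho\le C|D|$ when $E\ge W_*$.

Each frequency has the form $\nu_\mu=np_j+m\omega_{\rm C}$, so $(1+|\nu_\mu|)^{-1}=O(D_+/R)$. Thus (2.4) and Lemma 2.2 give
$$LQ=D+O(R^{-3}D_+),\qquad LD=-2w_{\rm C}+O(R^{-3}).$$
The noise coefficients of $Q$ and $D$ are $O(R^{-3})$ and $R^{-2}v+O(R^{-3}D_+)$, where $v=v_3^0-v_2^0$. Consequently,
$$dE=\Big[\frac{D\,v\cdot u}{2R^3}+\frac{|v|^2}{4R^4}+O\Big(\frac\rho{R^3}+\frac{\rho\,|u|D_+}{R^4}+\frac{D_+}{R^5}\Big)\Big]dt+O(R^{-2}\rho)\,dB.\tag{5.1}$$
By *applying the torque $F$* we mean adding the control
$$u_4=\frac{R^3Fz_3^2W_{\rm R}}{\sigma_4\langle W_{\rm R}^2\rangle}.$$
It contributes $\frac12\varpi FD$ to the first term of (5.1), where $\varpi=W_{\rm R}^2/\langle W_{\rm R}^2\rangle$ is non-negative with mean one. On its own, it costs at most $CR^2\int F^2dt$.

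### 5.1 Locking

**Lemma 5.1.** *Lemma 4.2(ii) also holds for the two rays of the diagonal.*

*Proof.* Take $\zeta\in C^1$, and let $\xi(s)e_d$ be the maximizer in $\mathcal L(\zeta,\dot\zeta)$. Let $\chi(E)$ increase smoothly from $0$ at $W_*$ to $1$ at $W_*+\varepsilon$. Define $\Psi$ by $\Psi=0$ for $E\le W_*$ and
$$\Psi'(E)=\chi(E)(1+E-W_*)^{-1/2}.$$
The function $g=\Psi'(E)|D|$ is bounded uniformly in $\varepsilon$. We use the control $\xi(s)v_d^0$ together with the torque $F=-MR^{-3}\Psi'(E)D$.

In a small tube around $\zeta$, the ratio $D_+/R$ is small. So (5.1) and Lemma 3.1 give
$$\Psi(E)/R\le\int_0^s\big(-\tfrac14Mg^2+Cg\big)ds+o(1),\tag{5.2}$$
with $C$ independent of $M$ and $\varepsilon$.

Choose a smooth $\beta\ge0$ of mean one, supported in $\{W_{\rm C}<W_*\}$. Let $\beta_1$ be a periodic primitive of $1-\beta$. The function $\Psi'(E)\operatorname{sign}(D)\beta_1(Q)$ is smooth and bounded. Its drift is $g(1-\beta)+O(R^{-3})$. Hence $\int g\,ds=\int g\beta\,ds+o(1)$.

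On the support of $\beta$ we have $g\ge c\chi$. For a fixed large $M$, (5.2) therefore becomes
$$\Psi(E)/R+\int_0^sg^2ds\le C\,\big|\{s:\ Q\in\operatorname{supp}\beta,\ W_*<E<W_*+\varepsilon\}\big|+o(1).\tag{5.3}$$

An orbit of the unperturbed pendulum with $E=W_*$ spends a uniformly bounded total time near $\operatorname{supp}\beta$. Given $t_0$, the same bound (plus one) holds up to time $t_0$ for orbits with $|E-W_*|\le\varepsilon$, if $\varepsilon$ is small. On windows of length $t_0$, the pair $(Q,D)$ follows the unperturbed pendulum up to $o(1)$. So the right side of (5.3) is at most $C/t_0+o(1)$.

Since $\Psi(E)\ge c|D|-C$, both $\sup|Z_3-Z_2|$ and $\int g^2ds$ vanish when $R\to\infty$ and then $\varepsilon\to0$. In this limit, Lemma 3.2 for $e_d$ and Proposition 2.3(ii) give $Z\to\zeta$. The cost tends to $I(\zeta)$. ∎

### 5.2 Unlocking

**Lemma 5.2.** *Fix $z_0\ne0$ on the diagonal, a sign $\pm$, and a small $\delta>0$. For all small $\varepsilon$ and large $R$, the following holds from any $x$ with $|p_c/R-z_0|\le\varepsilon$ and $|p_e|\le1$.*

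*With probability at least $e^{-\delta R^2}$, the process reaches $\{\pm(Z_3-Z_2)\ge\varepsilon,\ |p_e|\le1\}$ within slow time $\delta$, while $|Z-z_0|\le\delta$.*

*Proof.* We treat the sign $+$; the other is identical. We stop when $|Z-z_0|=\delta$ or $|p_e|=\log^2R$. Polynomial factors in $p_e$ are then powers of $\log R$.

Each torque below exerts a force $fW_{\rm R}$ on rotor 4. The coefficient $f$, its drift and its noise coefficient are all $O(R^{1/2})$. Hence $p_4-fW_{\rm R}^{[1]}/p_3$ obeys the uncontrolled equation of $p_4$, up to $o(1)$ in the coefficients.

By Itô's formula, $|p_e|$ then stays below $\log^2R$ with probability tending to one. Also, the average of any fixed power of $|p_e|$ over a time $\ell\ge R^{1/2}$ is bounded by a constant, except with probability at most $R^{-1/4}$.

*Step 1: leaving the wells.* Suppose $E<W_*+1$, and put $a=1/100$. By Assumption 1.1, $W_{\rm C}$ has finitely many critical values, and the distance from $E$ to them is at most $C\rho$.

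Choose a smooth $\kappa$ on $[\min W_{\rm C},W_*+1]$ with
$$R^{-a}\le\kappa\le R^a,\qquad\int\kappa\le CR^{-a},\qquad|\kappa'|+|\kappa''|\le CR^{5a},$$
such that $\kappa=R^a$ within $R^{-2a}$ of the critical values. Apply $F=R^{-2}\kappa(E)D$ until $E=W_*+1$. With $c_0>0$ small and $\varpi_1$ a periodic primitive of $\varpi-1$, let
$$\Psi=\int_{\min W_{\rm C}}^E\kappa\ -\ c_0R^{-2}\kappa^2Dw_{\rm C}\ -\ \frac{\varpi_1(r_{\rm R})}{p_3}\Big(\frac{\kappa^2D^2}{2R^2}+\frac{c_0\kappa}{R^4}\Big).$$
By (5.1), the main drift of the first term is at least $\varpi\,(\frac12R^{-2}\kappa^2D^2+c_0\kappa R^{-4})$. The third term replaces $\varpi$ by $1$ in this expression. The second adds $c_0R^{-2}\kappa^2(2w_{\rm C}^2-D^2w_{\rm C}')$.

Apart from $O(\kappa R^{-3}\rho)$, all other terms together are at most $R^{-5/2}\rho^2+R^{-9/2}$. By Young's inequality, the drift of $\Psi$ is thus at least
$$cR^{-2}\kappa^2\rho^2+c_0\kappa R^{-4}-O(R^{-4}).$$
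Either $\kappa=R^a$ or $\rho\ge cR^{-2a}$. In both cases the drift exceeds $c(R^2F^2+R^{-4+a})$. Since $|\Psi|\le CR^{-a}$, Dynkin's formula shows that this step has expected cost $o(1)$ and expected duration $o(R^4)$.

*Step 2: changing the speed of rotation.* Put $y=E-W_*$ and $\eta=R^{-3/2}$. For $\eta/2\le y\le2\varepsilon^2R^2$, let $\Psi=R^{9/4}(1+y)^{7/8}$ and apply $F=\pm1/(\Psi'D)$. Then (5.1) gives
$$d\Psi=\Big[\pm\tfrac12\varpi+O\big((D_+/R)^{3/4}\big)\Big]dt+O\big(R^{1/4}D_+^{3/4}\big)dB .$$
Doubling or halving $y$ changes $\Psi$ by an amount $\ell\asymp y\Psi'\ge cR^{3/4}$. Over a time $C\ell$, we have:

* $\int(\varpi-1)dt=O(\ell/R)$, by integration by parts;
* an integrated drift error of at most $C\varepsilon^{3/4}\ell$, by the bound on averages of powers of $|p_e|$;
* a martingale variance $O(R^{-1/4}\ell^2)$.

For small $\varepsilon$, the doubling or halving thus succeeds within time $C\ell$, except with probability $R^{-1/5}$. As $D^2\ge4y$, it costs at most $CR^{-1/4}(1+y)^{1/8}$.

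There are at most $C\log R$ such stages. So we can move $y$ between any two values in $[\eta,\varepsilon^2R^2]$ at cost $C\varepsilon^{1/4}$, in time $C\varepsilon^{7/4}R^4$. The sign of $D$ does not change.

*Step 3: reversing the rotation.* Suppose $y=\eta$ and $D<0$. By Assumption 1.1, $W_{\rm C}$ is concave near each of its finitely many global maxima. Divide each arc between consecutive maxima into two concave ends and a middle part. In the middle parts, $|D|\ge c$ when $E$ is close to $W_*$.

Without control, the following hold up to time $R^{4/5}$, with probability tending to one. The energy $E$ changes by $o(\eta)$. Also, $Q$ satisfies $\dot Q=D$ and $\ddot Q=-2w_{\rm C}$ in integrated form, up to $o(1)$.

Since $D\le-\sqrt\eta$, the angle reaches a middle part within time $C\eta^{-1/2}=CR^{3/4}$. There we apply $F=M\eta$, with $M$ large, until $y=-\eta$. This takes a bounded time.

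We then switch the control off. The angle is now confined to one arc. In either end of the arc, concavity gives $|w_{\rm C}|\ge c(W_*-W_{\rm C})\ge c\eta$, and the force points toward the middle. So the angle leaves that end within time $C\eta^{-1/2}$.

Hence, within time $CR^{3/4}$, it is in the middle part with $D\ge c$. We apply $F=M\eta$ again until $y=\eta$. This step costs at most $CR^2\eta^2=o(1)$.

*Conclusion.* Use Step 1 if $y<1$. If then $D<0$, lower $y$ to $\eta$ and use Step 3. Finally, raise $y$ to $\varepsilon^2R^2$ and wait until $|p_e|\le1$.

By (3.1), with $\mathbb P_x$-probability at least $\exp(-C\varepsilon^{1/4}R^2)$, either the target is reached or $|Z-z_0|=\delta$, within slow time $C\varepsilon^{7/4}$. For small $\varepsilon$, Corollary 3.4 makes the second alternative negligible. ∎

## 6 Constructing a general path

**Lemma 6.1.** *For small $S$ and $y\neq0$, each of the following paths on $[0,S]$ has $J\le C\sqrt S$, locally uniformly in $y$:*

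*(i) $(y\mp s,\ y\pm s)$; (ii) $(\pm s^{1/4},\ y)$; (iii) $(\pm s^{1/4},\ 0)$.*

*The same holds for their mirror images.*

*Proof.* (i) Apply Lemma 5.2. From the point reached, follow the translate of the path, using Lemma 4.2(i).

(ii) We first change $p_2$ one scale at a time. Start with $|p_2|=r$ and $|p_e|\le1$. Use Lemmas 3.1 and 3.2 with $r$ in place of $R$, and with $u=\pm Mv_2^0$ for a large constant $M$. Proposition 2.3(ii) and (3.1) give constants $r_0,M',C$ with the following property for $r\ge r_0$.

With probability at least $e^{-Cr^2}$, within time $Cr^4$, either $|p_3|$ falls below $M'r$, or we reach a state with $|p_e|\le1$ in which $p_2$ has been multiplied by a factor in $[2,3]$. Meanwhile $|p_2|\le3r$. The same holds for a factor in $[\frac13,\frac12]$.

Suppose now that $|p_2|\le r_0$ and $|p_3|\ge cR$. As in Lemma 3.1, the bond ${\rm C}$ has a vanishing effect over bounded times. Without this bond, a force on rotor 1 can hold $r_{\rm L}$ at a point where $w_{\rm L}$ has the sign of our choice, and can then bring $p_1$ to zero. By the support theorem and compactness, we reach $\{\pm p_2\ge r_0,\ |p_e|\le1\}$ in bounded time, with probability bounded below.

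Starting from $|p_2|\le\varepsilon R$, we descend to $r_0$, fix the sign, and climb to $\pm p_2\in[\varepsilon R,3\varepsilon R]$. Summing geometric series gives a probability at least $e^{-C\varepsilon^2R^2}$ and a slow time at most $C\varepsilon^4$. By Corollary 3.4, for small $\varepsilon$ we may discard the event that $Z_3$ moves by $\delta$. This also removes the alternative $|p_3|<M'r$.

From the point $z$ reached, follow $(\pm(z_2^4+s)^{1/4},z_3)$. This path has $I^0\le C\sqrt S$.

(iii) We take the sign $+$. From a point of the disc $|z-(1,0)|\le1/10$, let $z_3$ decay with velocity $-\alpha_3z_3^{-3}$ at fixed $z_2$. Then move along the axis to $(2,0)$. By Lemma 4.2 and lower semicontinuity, $J$ is uniformly bounded on these paths.

Hence, for $r\ge r_0$, we can pass from the disc scaled by $r$ to an arbitrarily small relative neighborhood of $(2r,0)$. This takes time at most $Cr^4$, has probability at least $e^{-Cr^2}$, and keeps $|p_c|\le Cr$. Only $r_0$ depends on the neighborhood.

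By (F2) and concavity, $L(2+\log V)^2\le C\mathbf 1_K-c$. So from $|p|\le\delta'R$, the set $K$ is reached within time $C(\delta'R)^4$ with probability at least $1/2$. By (1.2), we may also require $|p|\le C\delta'R$ on the way.

By (F1), we then reach the disc at a scale $r\in[r_0,2r_0]$ in bounded time, with probability bounded below. Choose $r$ so that $\varepsilon R/r$ is a power of two. Successive doublings bring $Z$ as close as we wish to $(\varepsilon,0)$, with probability at least $e^{-C\varepsilon^2R^2}$, in slow time $C\varepsilon^4$. We finish with Lemma 4.2(ii) and let $\varepsilon\to0$. ∎

**Lemma 6.2.** *If $z_n\to z_0$, there are paths from $z_0$ to $z_n$ whose duration, diameter and $J$ tend to zero. Consequently, $J$ is lower semicontinuous without any restriction on initial points.*

*Proof.* For regular $z_0$, use straight segments at unit speed. For $z_0\neq0$ on a principal line, move along the line and then apply Lemma 6.1.

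It follows that any two non-zero points are joined by a path of finite $J$. Indeed, a sector is crossed by Lemma 4.2. The diagonal is entered along a segment, and an axis by free decay, using lower semicontinuity.

For $z_0=0$, it suffices to treat subsequences along which $z_n/|z_n|$ converges. By Lemma 6.1(iii) and the above, there are paths from $0$ to $z_n/|z_n|$ with bounded duration, diameter and $J$. Rescale them. ∎

**Proposition 6.3.** *For every path, $J(\zeta)\le I(\zeta)$.*

*Proof.* Let $I(\zeta)<\infty$. By (1.2), the constant path at the origin has $J=0$. Keep finitely many excursions of $\zeta$ from $0$, replace the others by $0$, and trim the ends of those kept. By subadditivity and Lemma 6.2, it suffices to treat a path that avoids the origin.

The Fourier coefficients decay rapidly. So for each $\varepsilon>0$ there is a finite family of lines, containing the principal ones, off which $A\le(1+\varepsilon)A^0$. The times that $\zeta$ spends off these lines form countably many intervals.

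Keep finitely many of them, including any that contain $0$ or $S$. If enough are kept, each remaining interval begins and ends on one ray and stays close to it. On such an interval, replace $\zeta$ by its orthogonal projection onto that ray.

Let $\mathbf n$ be the direction of the ray. Near the relevant compact part of the ray, $\mathcal H(z,t\mathbf n)\le C(1+t^2)$, and hence $(\mathbf n\cdot v)^2\le C(1+\mathcal L(z,v))$. The projected pieces thus have action at most $C\int(1+\mathcal L(\zeta,\dot\zeta))\,ds$, over a set of arbitrarily small measure.

The new path is uniformly close to $\zeta$. It is a finite concatenation of pieces of two kinds. Those lying in a ray have $J\le I$, by Lemmas 4.2 and 5.1. Those whose interior avoids the lines have $J\le I^0\le(1+\varepsilon)I$, by Lemmas 4.2 and 6.2. Lower semicontinuity completes the proof. ∎

*Proof of Theorem 1.4.* (i) For the upper bound, condition on $Z$ lying in a closed set and apply Proposition 3.3. For the lower bound, apply Proposition 6.3 to a short constant extension of the path.

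To see that the rate function is good, let $\zeta_n(0)=0$ and $I(\zeta_n)\le M$. For sufficiently large $R_n$, conditioning on the tube of radius $1/n$ around $\zeta_n$ costs at most $M+1/n$. By Proposition 3.3, a subsequence of $\zeta_n$ converges, and its limit has $I\le M$.

(ii) By contraction, $Z(S)$ satisfies a large deviation principle with a good rate function $U_S$. Waiting at the origin is free, so $U_S$ decreases to $U$. An excursion longer than $S$ costs at least $\lambda(0)\sqrt S$. Hence $U=U_S$ wherever $U<\lambda(0)\sqrt S$, and $U$ is good.

By (F3), $\|P^{SR^4}(x,\cdot)-\pi\|_0\le Ce^{-c\sqrt SR^2}$. Letting $S\to\infty$ transfers both bounds to $\pi$. The positivity of $\lambda(0)$ and (1.5) are proved in Appendix A. ∎

## 7 Proof of Theorem 1.2

Fix $x$ and $\theta$, and write $f=e^{\theta H}$, $\lambda=\lambda(\theta)$ and $\Delta_t=P^t(x,\cdot)-\pi$. Take $V$ and $K$ from (F2), for some $\theta'\in(\theta,1/T_h)$.

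Choose a smooth, compactly supported $\varphi\not\equiv0$ with $\mathbf 1_K\le\varphi\le1$. Let $\tilde P^t$ be the Feynman–Kac semigroup of $L-\varphi$. Duhamel's formula reads
$$P^t=\tilde P^t+\int_0^tP^s\varphi\tilde P^{t-s}ds=\tilde P^t+\int_0^t\tilde P^s\varphi P^{t-s}ds.\tag{7.1}$$
With $K_1=\operatorname{supp}\varphi\cup\{x\}$, put
$$g(t)=\sup_{K_1}\tilde P^tf,\qquad\mathsf q(t)=\pi(\tilde P^tf).$$

**Lemma 7.1.** *We have $g(t)\le e^{-(\lambda-o(1))\sqrt t}$ and $\mathsf q(t)=e^{-(\lambda+o(1))\sqrt t}$. Moreover,*
$$\mathsf q(t)=\int_t^\infty\pi(\varphi\tilde P^sf)\,ds.$$

*Proof.* Let $t=R^4$. By (1.2), trajectories with $H(x_t)>MR^2$ or $\int_0^t\varphi>MR^2$ contribute at most $Cte^{-cMR^2}$ to $g(t)$. Divide the remaining values of $H(x_t)/R^2$ into small intervals. It then suffices to show, for each $a$ and uniformly on $K_1$, that the event
$$F=\Big\{\int_0^t\varphi\le MR^2,\ H(x_t)\ge aR^2\Big\}$$
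has probability at most $e^{-(\lambda+\theta a-o(1))R^2}$.

We may assume $\mathbb P(F)\ge e^{-CR^2}$. Condition on $F$, and take a limit $(\zeta,\mathfrak c,Y)$ of $(Z,\mathfrak c_R,p_e(t)/R)$. Then $|\zeta(1)|^2+|Y|^2\ge2a$.

The supermartingale $V\exp(-\int LV/V)$ shows that, without conditioning,
$$\mathbb E\exp\int_0^t\Big(\frac c{1+|p|^2}-C\varphi\Big)dt'\le C.$$
By (3.1) and Fatou's lemma, $\mathbb E\int_0^1|\zeta|^{-2}ds<\infty$. So the durations $s_i$ of the excursions of $\zeta$ from $0$ add up to one. By scaling,
$$I(\zeta)-\tfrac\theta2|\zeta(1)|^2\ge\lambda\sum_i\sqrt{s_i}\ge\lambda.$$

Solving the equation for $p_b$ over the last $R$ units of time gives
$$\frac{p_b(t)}R=\frac{\sigma_b}{R^2}\int_{t-R}^te^{-\gamma_b(t-t')}u_b\,dt'+o(1).$$
By Cauchy–Schwarz, $\mathfrak c(\{1\})\ge\sum_bY_b^2/(2T_b)\ge\theta|Y|^2/2$. Together with Proposition 3.3, this gives $\mathfrak c[0,1]\ge\lambda+\theta a$. The bound on $g$ follows.

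By (7.1), on $K_1$,
$$P^s\tilde P^tf\le g(s+t)+\int_t^\infty g.\tag{7.2}$$
Letting $s\to\infty$ gives $\mathsf q(t)\le\int_t^\infty g$. The formula for $\mathsf q$ now follows by integrating (7.1) against $\pi$.

For the lower bound, start from $\pi$ and follow a nearly optimal path in (1.4), using Theorem 1.4(i). During the slow times $[\delta,1-\delta]$ the process avoids $\operatorname{supp}\varphi$. By stationarity,
$$\mathsf q\big((1-2\delta)R^4\big)\ge\exp\Big(-R^2\big(I(\zeta)-\tfrac\theta2|\zeta(1-\delta)|^2+o(1)\big)\Big).$$
Now let $\delta\to0$. ∎

The next estimate is what rules out cancellations in $\Delta_t$.

**Lemma 7.2.** *For $t\ge2$, we have $\int_t^\infty g\le C\,\mathsf q(t-1)$.*

*Proof.* By monotone convergence, the local estimate below need only be checked for smooth compactly supported $f\ge0$. The operator $\partial_t-L+\varphi$ is hypoelliptic. The closed graph theorem therefore gives
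$$g(t)\le C\int_{t-1}^{t+1}\int_{K_2}\tilde P^sf(y)\,dy\,ds,$$
where $K_2$ is a compact neighborhood of $K_1$ and $C$ is independent of $f$ and $t$.

By (F1), the measure $\sum_{j\ge1}2^{-j}(\varphi\pi)P^j$ has an almost everywhere positive density. The adjoint of $L$ equals $\gamma_1+\gamma_4$ plus the generator of the hypoelliptic diffusion with reversed drift. Hence $\int p_1(y',y)\,dy'=e^{\gamma_1+\gamma_4}$ for every $y$. One more application of $P^1$ thus gives a density that is positive everywhere.

Each term has a continuous density, and $\tilde P^j\ge e^{-j}P^j$. By compactness, there is $N$ such that
$$\mathbf 1_{K_2}dy\le C\sum_{j\le N}(\varphi\pi)\tilde P^j.$$
Insert this above and use the formula for $\mathsf q$. ∎

*Proof of Theorem 1.2.* Applying (7.1) to $\delta_x-\pi$ gives
$$\Delta_t=\delta_x\tilde P^t-\pi\tilde P^t+\int_0^t(\varphi\Delta_s)\tilde P^{t-s}ds.\tag{7.3}$$

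*Upper bound.* First let $\theta=0$. Put $d(t)=\sup_{y\in K_1}\|P^t(y,\cdot)-\pi\|_0$ and $\Lambda=\liminf\big(-t^{-1/2}\log d(t)\big)$. By (F3), $\Lambda>0$. Suppose that $\Lambda<\lambda$.

Write $P^t-\pi=(P^s-\pi)(P^{t-s}-\pi)$ and use the second form of (7.1). We obtain
$$d(t)\le2\mathsf k(t-s)+\int_0^{t-s}\mathsf k(r)\,d(t-s-r)\,dr,\qquad \mathsf k(r)=\sup_{y\in K_1}|P^s(y,\cdot)-\pi|(\tilde P^r1).$$
By (7.2), $\mathsf k(r)\le\min\big(d(s),e^{-(\lambda-o(1))\sqrt r}\big)$. Taking $s=\varepsilon t$ gives
$$\Lambda\ge\min\Big\{\lambda\sqrt{1-\varepsilon},\ \min_{0\le r\le1-\varepsilon}\big[\max(\Lambda\sqrt\varepsilon,\lambda\sqrt r)+\Lambda\sqrt{1-\varepsilon-r}\,\big]\Big\}.$$
If $a=\max(\varepsilon,r)\le1/9$, the bracket is at least $\Lambda(1+\sqrt a-2a)>\Lambda$. If $r\ge1/9$, it is at least $(\lambda-\Lambda)/3+\Lambda\sqrt{1-\varepsilon}$. For small $\varepsilon$ the right side thus exceeds $\Lambda$, a contradiction.

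For general $\theta$, (7.3) gives
$$\|\Delta_t\|_\theta\le g(t)+\mathsf q(t)+\int_0^t\|\Delta_s\|_0\,g(t-s)\,ds.$$
Since $\lambda(0)\ge\lambda$ and $\sqrt s+\sqrt{t-s}\ge\sqrt t$, the upper bound follows.

*Lower bound.* Applied to $f$, identity (7.3) gives
$$\mathsf q(t')\le\|\Delta_{t'}\|_\theta+g(t')+\int_0^{t'}\|\Delta_s\|_0\,g(t'-s)\,ds.\tag{7.4}$$
Fix a small $\delta>0$ and $\Lambda\in(\lambda,(1+\sqrt\delta)\lambda)$. Given a large time $t_1$, let $t$ maximize $\mathsf q(t)e^{\Lambda\sqrt t}$ on $[0,t_1/(1-2\delta)]$. By Lemma 7.1, $t\sim t_1/(1-2\delta)$. In particular, $(1-\delta)t\ge t_1$.

Integrate (7.4) over $t'\in[t-\ell,t]$, where $\ell$ is a constant. Both $\mathsf q$ and $\|\Delta_s\|_0$ are non-increasing. So Lemma 7.2 gives
$$\begin{aligned}\ell\,\mathsf q(t)\le{}&\int_{t-\ell}^t\|\Delta_{t'}\|_\theta\,dt'+C\ell\,\|\Delta_{t_1}\|_0\\&+C\mathsf q(t-\ell-1)+C\int_0^{(1-\delta)t}\|\Delta_s\|_0\,\mathsf q(t-\ell-1-s)\,ds.\end{aligned}$$
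For large $t$ and $s\le(1-\delta)t$, the choice of $t$ implies
$$\mathsf q(t-\ell-1-s)\le2\mathsf q(t)e^{\Lambda(\sqrt t-\sqrt{t-s})}\le2\mathsf q(t)e^{\Lambda\sqrt s/(1+\sqrt\delta)}.$$
By the upper bound already proved, the last two terms are at most $C'\mathsf q(t)$, with $C'$ independent of $\ell$. Taking $\ell=2C'$, we obtain
$$\mathsf q(t)\le C\sup_{t_1\le t'\le t}\|\Delta_{t'}\|_\theta .$$
For $\theta=0$ the supremum is $\|\Delta_{t_1}\|_0$, and we conclude by letting $\delta\to0$.

For $0<\theta<\theta''<1/T_h$, (1.2) bounds the supremum by $Ct\|\Delta_{t_1}\|_{\theta''}$. Hence
$$\liminf_{t\to\infty}t^{-1/2}\log\|\Delta_t\|_{\theta''}\ge-\lambda(\theta).$$
The function $\lambda$ is finite and concave, hence continuous on $(0,1/T_h)$. Letting $\theta\uparrow\theta''$ completes the proof. ∎

**Remark 7.3.** Outside case (i) of Theorem 1.3, we have no closed form for (1.4). The proof also uses the absence of pinning, which ensures that every resonant term of order $R^{-2}$ involves an outer angle. With pinning, or in longer chains, resonant terms without such an angle appear, and the action would have to be reconsidered.

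## A The variational problem

Put $e=|\zeta|^2/2$, $g_j(\beta)=\alpha_j\beta(1-T_j\beta)$ and $g_*=\min(g_2,g_3)$.

If $I(\zeta)<\infty$, then $e$ is absolutely continuous. To see this, take $\beta>0$ small, with $\xi=\beta z_je_j$ at regular points and $\xi=\beta z$ on the principal lines. Since $A_{jj}\le Cz_j^{-4}$, we have $\mathcal H(z,\xi)\le0$. Thus $(\zeta_j^2)'\le C\mathcal L$ almost everywhere on $\{\zeta_j\ne0\}$, which implies the claim.

*Proof of Theorem 1.3.* The resonant terms of $A(z)$ annihilate $z$. So, for $0\le\beta\le1/T_h$ and $z\ne0$,
$$\mathcal H(z,\beta z)=-\sum_{j:\,z_j\ne0}\frac{g_j(\beta)}{z_j^2},\qquad\text{whence}\quad\mathcal L(\zeta,\dot\zeta)\ge\beta\dot e+\frac{g_*(\beta)}{2e}.\tag{A.1}$$
Let $\mathcal G=\int_\theta^{1/T_h}g_*\,d\beta$. Let $\beta(s)$ decrease from $1/T_h$ to $\theta$ on $[0,1]$, with $-\dot\beta\,g_*(\beta)=\mathcal G$. Integrating by parts gives
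$$I(\zeta)-\theta e(1)\ge\int_0^1\Big(-\dot\beta e+\frac{g_*(\beta)}{2e}\Big)ds\ge\sqrt{2\mathcal G}>0.\tag{A.2}$$

Now repeat this on the $j$-th axis, with $g_j$ and $T_j$ in place of $g_*$ and $T_h$. Write $\mathcal G_j=\int_\theta^{1/T_j}g_j\,d\beta$. The path $e=g_j(\beta)/\sqrt{2\mathcal G_j}$ satisfies $\dot e=-g_j'(\beta)/(2e)$, and it gives equality in both (A.1) and (A.2). Hence $\lambda(\theta)\le\sqrt{2\mathcal G_j}=\lambda_j(\theta)$.

Under the condition in (i), $g_*=g_h$ on $[\theta,1/T_h]$. This proves (i). The lower bound in (ii) follows from $g_*\ge\alpha_{\min}\beta(1-T_h\beta)$.

On the diagonal $\zeta=(y,y)$, with $\alpha=\alpha_2+\alpha_3$, we have
$$\mathcal L=\frac{y^4}{4\alpha\bar T}\Big(2\dot y+\frac\alpha{y^3}\Big)^2.$$
Climbing from the origin with $\dot y=\alpha/(2y^3)$ therefore costs $y^2/\bar T$. The subsequent free decay costs nothing and lasts $y^4/(4\alpha_{\min})$. By scaling, $\lambda(0)\le2\sqrt{\alpha_{\min}}/\bar T$.

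If $\alpha_h\ge\alpha_{h'}$, then $\bar T\ge T_h/2$, which gives the upper bound in (ii). Otherwise (i) applies. ∎

*Proof of (1.5).* The lower bound is (A.1) with $\beta=1/T_h$. The time-reversed free decay has $I\le I^0=\sum_jz_j^2/(2T_j)$. The climb along the diagonal gives the last inequality. ∎

**Remark A.1.** Resonances off the diagonal can make the second inequality of (1.5) strict. Take $W_{\rm I}=-\cos$, $\alpha_3=16\alpha_2$ and $T_1\ne T_4$. The resonant line $z_3=2z_2$, with $k=(2,-1)$, is then invariant under the free decay. Along the reversed decay, the unique maximizer for $I^0$ is $\xi=(z_2/T_1,z_3/T_4)$, and $k\cdot\xi\neq0$. Hence $I<I^0$ for this path.
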